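\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\AC}{\widetilde{\mathrm{C}}}
\newcommand{\AR}{\widetilde{\mathrm{R}}}
\newcommand{\unit}[1]{\langle #1\rangle}
\newcommand{\EE}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\title{Circuits from the Asymptotic Spectrum:\\ How Cheap Are Tensors with Many Modes?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a tensor with three modes, Strassen's duality expresses the circuit complexity of its
Kronecker powers as a maximum over the asymptotic spectrum. From four modes on, circuit
complexity is not submultiplicative, and this maximum measures only rank.

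We show that the spectrum nevertheless governs circuits for any number of modes. Every
monotone, submultiplicative upper bound on asymptotic circuit complexity can be replaced by the
maximum of the powers of spectral points that lie below it. The complexity itself is the
minimum of these maxima. Applied to averages of incompatible contraction orders, this duality
turns inequalities between spectral points into circuits.

We combine it with the recently discovered nonpositive curvature of spectral distances. Over
every field, all $4$-mode tensors have asymptotic circuit exponent at most $1.509$, whereas the
worst-case rank exponent is $2$. The graph tensor of $K_4$ has circuit exponent at most
$3.731$; the previous bounds were $3.375$ from below and $3.9999$ from above. Tetrahedra in
$3$-uniform hypergraphs can be counted in time $O(n^{3.714})$, and Max-$3$-SAT can be solved in
time $O(1.904^n)$. For $d$ modes, the duality gives a short proof of the exponent
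$O(d/\sqrt{\log d})$.
\end{abstract}

\section{Introduction}

Many algorithms spend their time evaluating a large Kronecker power $T^{\otimes k}$ of a small
tensor $T$. Matrix multiplication and subset convolution are examples with three modes.
Contracting a fixed tensor network and counting hypercliques are examples with more. The cost
of these tasks is measured by the \emph{asymptotic circuit complexity} $\AC(T)$, the
exponential growth rate in $k$ of the smallest arithmetic circuit for $T^{\otimes k}$.

\paragraph{Rank and Its Dual.}
With three modes, $\AC(T)$ equals the asymptotic rank $\AR(T)$. Strassen~\cite{Str88} proved
that $\AR(T)$ is the largest value at $T$ of a \emph{spectral point}, that is, of a normalized
tensor parameter that is monotone, additive and multiplicative. One can therefore establish
that a fast algorithm exists by proving an inequality for all spectral points. This is how
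OpenAI~\cite{OAIub} obtained $\omega\le 9/4$.

\paragraph{More Modes.}
Brand, Curticapean, Kaski, Li, Orzel, Seppelt and Wang~\cite{BCK} initiated the study of $\AC$
for $d\ge4$ modes, where it can be much smaller than $\AR$. They showed that
submultiplicativity of circuit complexity on four modes would force $\omega=2$, and they asked
what can be retained of the theory for rank. Let $\eta_d$ be the infimum of all $\beta$ such
that $\AC(T)\le n^\beta$ for all $n$ and all $T\in(\bbF^n)^{\otimes d}$. They proved
$\eta_4\le2.2967$ and $\eta_d\le d/2+1$, and asked whether the second bound is asymptotically
tight.

\paragraph{Recent Developments.}
The spectral method has since settled much of the rank side. It is now known that $\omega=9/4$
and that the graph tensor of $K_d$ has rank exponent $d^2/4$; see~\cite{Zhou,WCLG} and the
references there. Consequently, the worst-case rank exponent is $d/2$ for even $d$.

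Circuits have advanced by other means. Algebraic identities that split a crossing of wires
into pieces suited to different cuts underlie the announced refutations of the Exponential
Time Hypothesis~\cite{OAIeth,Ant}. The Hyperclique Conjecture was refuted soon
afterwards~\cite{ALPPW,CIMY,Fis}. For a fixed number of modes, the resulting savings are small.
Using Fischer's identity~\cite{Fis}, Wang, Cao, Li and Gao~\cite{WCLG} placed the circuit
exponent of $K_4$ between $27/8$ and $4-23/120000$.

\subsection{Our Results: A Duality for Circuits}

\paragraph{The Duality.}
Call a function $\psi$ on tensors a \emph{gauge} if it is monotone under restriction,
submultiplicative under Kronecker products, and equal to $1$ on rank-one tensors. Call it a
\emph{circuit gauge} if in addition $\AC\le\psi$. Asymptotic rank is a circuit gauge, and so is
the cost of contraction along any fixed tree (Lemma~\ref{lem:tree}). A \emph{character} is a
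gauge that is multiplicative and subadditive under direct sums. The characters are the powers
$\phi^\alpha$ of spectral points with $0\le\alpha\le1$.

\begin{theorem}[Spectral duality for circuits]\label{thm:main}
Over every field and for any number of modes, every nonzero tensor $T$ satisfies
\[
 \AC(T)=\min_{\psi}\ \max_{\lambda\le\psi}\ \lambda(T),
\]
where $\psi$ ranges over circuit gauges and $\lambda$ ranges over the characters that are at
most $\psi$ on all tensors. Moreover, weighted geometric means of circuit gauges are circuit
gauges.
\end{theorem}

The substance of the theorem is the inequality ``$\le$''. A geometric mean of several
algorithms' costs is never better than the best of them. The maximum over the characters below
that mean, however, can be better than all of them.

\paragraph{Four Modes.}
The first order at which rank and circuits differ is also the one that our method treats most
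precisely.

\begin{theorem}[Upper bounds in order four]\label{thm:four}
Over every field,
\begin{enumerate}
\item[(a)] $\eta_4\le1.509$;
\item[(b)] the graph tensor $T_{K_4,n}$ has circuits of size $O(n^{3.731})$;
\item[(c)] the tetrahedron tensor
$H_n=\sum_{i,j,k,\ell\in[n]}x_{jk\ell}\,y_{ik\ell}\,z_{ij\ell}\,w_{ijk}$ has circuits of size
$O(n^{3.714})$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Algorithms]\label{cor:alg}
The $4$-hypercliques of an $n$-vertex $3$-uniform hypergraph can be counted deterministically
in time $O(n^{3.714})$. Max-$3$-SAT on $n$ variables can be solved deterministically in time
$O(1.904^n)$.
\end{corollary}

The papers~\cite{ALPPW,CIMY,Fis} obtain $n^{4-\varepsilon}$ and $(2-\varepsilon)^n$ for these
problems. We know of no earlier explicit exponents close to ours. Table~\ref{tab} collects the
comparisons.

\paragraph{Many Modes.}
The bound $d/2+1$ is not tight, even up to a constant factor.

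\begin{theorem}[Upper bound for $d$ modes]\label{thm:many}
Over every field and for all $d\ge4$, we have $\eta_d\le3.42\,d/\sqrt{\log_2d}$. If $d$ is a
power of two, the constant can be replaced by $1.71$.
\end{theorem}

The factor $\sqrt{\log d}$ is the one achieved by the contraction algorithms
of~\cite{OAIeth,Ant}, and we do not claim this rate as new. What Theorem~\ref{thm:main} adds is
a half-page derivation that holds for arbitrary tensors over any field. We prove no lower
bounds, and we do not know whether any of the exponents above is optimal.

\begin{table}[ht]
\centering
\begin{tabular}{||l c c c||}
\hline
Circuit exponent of & Brand et al.~\cite{BCK} & Later work & This paper\\
\hline\hline
all $4$-mode tensors & $2.2967$ & $2-23/240000$ & $1.509$\\
\hline
$T_{K_4,n}$ & $4.634$ & $4-23/120000$~\cite{WCLG} & $3.731$\\
\hline
the tetrahedron $H_n$ & $4$ & $4-\varepsilon$~\cite{ALPPW,CIMY,Fis} & $3.714$\\
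\hline
\end{tabular}
\caption{Upper bounds in order four. The entry $2-23/240000$ follows from the entry below it by
the star decomposition of~\cite{BCK}.}\label{tab}
\end{table}

\subsection{Our Techniques: Averaging Incompatible Cuts}

A character assigns a distance to each pair of modes, namely the logarithm of its value on a
single edge between them. Consider four modes and the geometric mean of the flattening ranks
across the cuts $12|34$ and $14|23$. Under this gauge, the modes form a square with sides $1/2$
and diagonals $1$. No character can have these distances, because OpenAI~\cite{OAIgeo} showed
that spectral distances embed in $\mathrm{CAT}(0)$ spaces. Every character below the gauge has
diagonals of total length at most $\sqrt2$ rather than $2$.

A duality argument converts this deficit into a decomposition of a fixed Kronecker power into
summands whose total gauge is small. The decomposition can itself be powered, since the gauge
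is submultiplicative. Every product of summands is then cheap for at least one of the two
cuts. We contract each product along the cut that suits it.

The duality argument adapts Berkovich's proof that a spectral radius is attained by a
multiplicative seminorm~\cite{Ber}. Contraction trees as a cost model were studied by Austrin,
Kaski and Kubjas~\cite{AKK}, and the restriction of arbitrary tensors from stars is taken
from~\cite{BCK}. Interpolation between spectral points and geodesics between modes appear
in~\cite{VZ,OAIgeo}; we prove the version that we need. The idea of evaluating different
summands along different cuts is that of~\cite{OAIeth,Ant,Fis}. Our contribution is to replace
the search for individual identities by a duality that applies to all tensors. The one recent
result that our proofs depend on is Theorem~\ref{thm:geo}.

\section{Preliminaries}

Logarithms are in base two, and $\bbF$ is an arbitrary field.

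\subsection{Algebraic Complexity}

\paragraph{Tensors.}
Tensors are set-multilinear polynomials whose modes are indexed by a finite set $V$ with
$|V|\ge3$. We write $U\le U'$ if $U$ arises from $U'$ by a linear substitution in each mode, and
call $U,U'$ \emph{equivalent} if also $U'\le U$. We write $\oplus$ for direct sums, $\otimes$
for Kronecker products, $U^k$ for $U^{\otimes k}$, and $\unit r$ for the diagonal tensor of size
$r$. Note that $\sum_iU_i\le\bigoplus_iU_i$. Conversely, if $U\le\bigoplus_iU_i$, then
$U=\sum_iU_i'$ for tensors $U_i'\le U_i$ in the variables of $U$.

For $S\subseteq V$, let $\RR_S(U)$ be the rank of the flattening of $U$ across
$S\,|\,V\setminus S$. A tensor is \emph{concise} if $\RR_{\{i\}}$ equals the dimension of mode
$i$ for all $i$. Every nonzero tensor is equivalent to a concise one.

The edge tensor $E_{ij}(n)$ is the $n\times n$ identity matrix on modes $i$ and $j$, with all
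other modes one-dimensional; $E_{ii}(n)$ is $\unit1$. The graph tensor $T_{G,n}$ is the
Kronecker product of $E_{ij}(n)$ over the edges of $G$. We regard a tensor on $V$ as a tensor on
any $W\supseteq V$ by adding one-dimensional modes. If $T$ has dimensions $n_i$, then for every
$y\in W$,
\begin{equation}\label{eq:star}
 T\le\bigotimes_{i\in V}E_{iy}(n_i),
\end{equation}
by substituting the coefficients of $T$ into mode $y$.

\paragraph{Arithmetic Circuits.}
As in~\cite{BCK}, $\CC(U)$ is the least number of wires in a circuit for $U$, where wires may
carry scalars. We set $\AC(U)=\limsup_k\CC(U^k)^{1/k}$, after replacing $U$ by an equivalent
concise tensor. The following facts are standard; compare~\cite[Appendix~B]{BCK}.

\begin{fact}[Yates's algorithm and closure properties]\label{fact}\leavevmode
\begin{enumerate}
\item[(i)] The $k$-th power of a fixed $m\times n$ matrix can be applied with
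$O(k\max(m,n)^{k})$ wires. The $k$-th power of the bilinear map of a concise $3$-mode tensor
$U$ can be computed with $(\AR(U)+o(1))^k$ wires.
\item[(ii)] If $U'\ne0$, then $\CC(U)\le\CC(U\otimes U')$. Hence $\AC(U^k)=\AC(U)^k$.
\item[(iii)] If $U\le U'$, then $\AC(U)\le\AC(U')$.
\end{enumerate}
\end{fact}

Part (iii) follows from (i), because a circuit for a concise tensor reads all its variables.
By (i), the powers of a non-concise $U$ with dimensions at most $n$ have circuits of size
$(\max\{n,\AC(U)\}+o(1))^k$. Our bounds are all at least $n$, so they hold for such tensors too.

\subsection{Spectral Geometry}

A \emph{spectral point} is a monotone, multiplicative function $\phi$ that is additive under
$\oplus$ and has $\phi(\unit1)=1$. Strassen's duality~\cite{Str88} states that
$\AR(U)=\max_\phi\phi(U)$. All gauges are understood to vanish at $0$. By monotonicity, they are
at least $1$ elsewhere.

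For a character $\lambda$, put $\delta_{ij}=\delta(i,j)=\log\lambda(E_{ij}(2))$. A monotone
multiplicative function on the positive integers is a power, so
$\lambda(E_{ij}(n))=n^{\delta_{ij}}$. We quote the next theorem in the form recorded
in~\cite[Section~2.3]{WCLG}.

\begin{theorem}[Geometry of spectral points]\label{thm:geo}
For every spectral point on a finite set $V$ of modes, over any field:
\begin{enumerate}
\item[(a)] \textup{\cite{OAIgeo}} $\delta$ is a pseudometric whose metric quotient embeds
isometrically in a $\mathrm{CAT}(0)$ space.
\item[(b)] \textup{\cite[Lemma~5.1]{Zhou}}
$4\sum_{\{i,j\}}u_iu_j\delta_{ij}\le(\sum_iu_i)^2$ for all $u\in\mathbb R_{\ge0}^V$.
\end{enumerate}
\end{theorem}

We use two standard properties of $\mathrm{CAT}(0)$ spaces~\cite{Stu}. First, if
$\delta(a,y)=t\,\delta(a,b)$ and $\delta(y,b)=(1-t)\delta(a,b)$, then every $z$ satisfies
\begin{equation}\label{eq:cat}
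 \delta(z,y)^2\le(1-t)\,\delta(z,a)^2+t\,\delta(z,b)^2-t(1-t)\,\delta(a,b)^2 .
\end{equation}
Second, any four points satisfy
\begin{equation}\label{eq:quad}
 \delta_{13}^2+\delta_{24}^2\le\delta_{12}^2+\delta_{23}^2+\delta_{34}^2+\delta_{41}^2 .
\end{equation}
We need (b) only for three modes, where it is the rectangular matrix multiplication bound
of~\cite{Uzn,ABZ}. Taking $u=(A,A,B)$ with $A,B>0$ gives
\begin{equation}\label{eq:rect}
 A\,\delta_{12}+B\,(\delta_{13}+\delta_{23})\le\Phi(A,B):=A+B+\frac{B^2}{4A}.
\end{equation}

\section{Gauges and the Asymptotic Circuit Complexity}

This section proves Theorem~\ref{thm:main}. We first show that characters describe the cheapest
decompositions of Kronecker powers, and then turn decompositions into circuits.

\subsection{Characters}

\begin{lemma}[Characters are powers of spectral points]\label{lem:power}
Every character $\lambda$ equals $\phi^\alpha$ on nonzero tensors, for some spectral point
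$\phi$ and some $\alpha\in[0,1]$. In particular, its distances satisfy the triangle inequality,
\eqref{eq:cat} and~\eqref{eq:quad}.
\end{lemma}

\begin{proof}
We have $\lambda(\unit r)=r^\alpha$, where $\alpha\le1$ by subadditivity. If $\alpha=0$, then
$\lambda=1$ on nonzero tensors, since each is a restriction of some $\unit r$. Otherwise put
$\phi=\lambda^{1/\alpha}$. It remains to check additivity. Expand
\begin{equation}\label{eq:binom}
 (U\oplus U')^k=\bigoplus_{j=0}^k\Bigl\langle\binom kj\Bigr\rangle\otimes U^j\otimes U'^{\,k-j},
\end{equation}
and let $m_k=\max_j\binom kj\phi(U)^j\phi(U')^{k-j}$. Monotonicity and subadditivity of
$\lambda$ give $m_k\le\phi(U\oplus U')^k\le(k+1)^{1/\alpha}m_k$. Finally,
$m_k^{1/k}\to\phi(U)+\phi(U')$.
\end{proof}

\begin{lemma}[Duality for gauges]\label{lem:dual}
Let $\psi$ be a gauge, and let $\rho(U)$ be the infimum of $\sum_i\psi(U_i)$ over all finite
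families with $U\le\bigoplus_iU_i$. Then every nonzero $T$ satisfies
\[
 \inf_k\rho(T^k)^{1/k}=\max_{\lambda\le\psi}\lambda(T),
\]
where $\lambda$ ranges over characters.
\end{lemma}

\begin{proof}
The function $\rho$ is a subadditive gauge, and $\rho\le\psi$. Let $c$ be the left-hand side.
Every character below $\psi$ is also below $\rho$, and thus has $\lambda(T)\le c$.

For the converse, let $\mathcal N$ be the set of subadditive gauges $\nu\le\rho$ with
$\nu(T^k)\ge c^k$ for all $k$. It contains $\rho$ and is closed under pointwise infima of
chains. By Zorn's lemma it has a minimal element $\nu$. We show that $\nu$ is multiplicative.

Put $\tilde\nu(U)=\lim_k\nu(U^k)^{1/k}$. The limit exists and equals the infimum by Fekete's
lemma, and $\tilde\nu$ is a gauge. For $\varepsilon>0$ there is a $K$ with
$\nu(U^j)\le K(\tilde\nu(U)+\varepsilon)^j$ for all $j$, and likewise for $U'$. Hence
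\eqref{eq:binom} gives
\[
 \nu((U\oplus U')^k)\le K^2\,(\tilde\nu(U)+\tilde\nu(U')+2\varepsilon)^k ,
\]
so $\tilde\nu$ is subadditive. Thus $\tilde\nu\in\mathcal N$, and $\tilde\nu=\nu$ by minimality.
It follows that $\nu(U^k)=\nu(U)^k$ for all $U$, and that $\nu(T)=c$.

For a nonzero tensor $S$, define
\[
 \nu_S(U)=\lim_{k\to\infty}\frac{\nu(U\otimes S^k)}{\nu(S)^k}.
\]
The sequence is nonincreasing and starts at $\nu(U)$. The limit is monotone and subadditive,
and $\nu_S(\unit1)=1$. It is submultiplicative because
$\nu(U\otimes U'\otimes S^{2k})\le\nu(U\otimes S^k)\,\nu(U'\otimes S^k)$. Whenever
$\nu_S\in\mathcal N$, minimality forces the sequence to be constant, so that
\begin{equation}\label{eq:mult}
 \nu(U\otimes S)=\nu(U)\,\nu(S)\quad\text{for all }U.
\end{equation}
For $S=T$ we have $\nu_T(T^j)=c^j$, so \eqref{eq:mult} holds for $T$. This in turn gives
$\nu_S(T^j)=c^j$ for every nonzero $S$, so \eqref{eq:mult} holds for all $S$. Therefore $\nu$ is
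a character with $\nu\le\psi$ and $\nu(T)=c$.
\end{proof}

\subsection{From Decompositions to Circuits}

\begin{lemma}[Sums of compatible tensors]\label{lem:sum}
Let $U_1,\dots,U_s$ be nonzero tensors. Suppose that the numbers $c_1,\dots,c_s$ satisfy
$\AC(\bigotimes_iU_i^{\ell_i})\le\prod_ic_i^{\ell_i}$ for all integers $\ell_i\ge0$. Then
$\AC(\bigoplus_iU_i)\le\sum_ic_i$.
\end{lemma}

\begin{proof}
We may take the $U_i$ to be concise. Note that $c_i\ge1$. Fix an integer $L\ge1$. There are
finitely many tensors $B=\bigotimes_iU_i^{\ell_i}$ with all $\ell_i\le L$. Hence there is a
constant $K$ such that each of them satisfies $\CC(B^m)\le K(2\prod_ic_i^{\ell_i})^m$ for all
$m$.

The $k$-th power of $\bigoplus_iU_i$ is the sum, on disjoint variables, of the tensors
$U_\sigma=U_{\sigma_1}\otimes\dots\otimes U_{\sigma_k}$ for $\sigma\in[s]^k$. Suppose that $i$
occurs $k_i$ times in $\sigma$. Put $m=\lceil k/L\rceil$ and $\ell_i=\lceil k_i/m\rceil\le L$,
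so that $k_i\le m\ell_i\le k_i+m$. Then $U_\sigma$ is a Kronecker factor of $B^m$, and
Fact~\ref{fact}(ii) gives
\[
 \CC(U_\sigma)\le K\Bigl(2\prod_ic_i\Bigr)^{m}\prod_ic_i^{k_i}.
\]
Summing over $\sigma$ shows that $\AC(\bigoplus_iU_i)\le(2\prod_ic_i)^{1/L}\sum_ic_i$. Now let
$L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\psi$ be a circuit gauge and let $c>\max_{\lambda\le\psi}\lambda(T)$. By
Lemma~\ref{lem:dual}, there are $k$ and nonzero $U_i$ with $T^k\le\bigoplus_iU_i$ and
$\sum_i\psi(U_i)<c^k$. Since $\AC\le\psi$ and $\psi$ is submultiplicative,
Lemma~\ref{lem:sum} applies with $c_i=\psi(U_i)$. It yields $\AC(T)^k<c^k$. This proves
``$\le$''.

For equality, consider
\[
 \psi_T(U)=\inf\{\,r\,\AC(T)^k : U\le\unit r\otimes T^k,\ r\ge1,\ k\ge0\,\}.
\]
This is a gauge, and it is a circuit gauge because
$\AC(\unit r\otimes T^k)\le r\,\AC(T)^k$. Every $\lambda\le\psi_T$ satisfies
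$\lambda(T)\le\psi_T(T)\le\AC(T)$.

Finally, a weighted geometric mean of gauges is a gauge, and it is at least their minimum.
\end{proof}

Our basic circuit gauges come from trees. A \emph{contraction tree} $\tau$ has leaf set $V$ and
internal nodes of degree three. An internal node $v$ splits $V$ into three parts. Merging the
modes within each part turns a tensor $U$ into a $3$-mode tensor $U_v$.

\begin{lemma}[Contraction along a tree]\label{lem:tree}
The function $F_\tau(U)=\max_v\AR(U_v)$ is a circuit gauge.
\end{lemma}

\begin{proof}
It is clearly a gauge. Let $U$ be concise, and root $\tau$ at a leaf $z$. For the set $S$ of
leaves below an edge, let $\mathcal F_S$ be the span of the forms obtained from $U$ by fixing
the inputs outside $S$. Choose a basis of each $\mathcal F_S$. For a single leaf, take its
variables. For $S=V\setminus\{z\}$, take the coefficients of the variables of $z$.

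If the children of $v$ have leaf sets $A$ and $B$, then
$\mathcal F_{A\cup B}\subseteq\mathcal F_A\otimes\mathcal F_B$. The bilinear map that expresses
the basis of $\mathcal F_{A\cup B}$ in terms of the other two bases is a concise tensor
equivalent to $U_v$. For $U^k$, all these bases and maps are replaced by their $k$-th powers.
We evaluate them from the leaves upward by Fact~\ref{fact}(i), and finish with an inner product
at $z$.
\end{proof}

\section{Generic Tensors and Steiner Points}

By~\eqref{eq:star}, the value of a character on an arbitrary tensor is bounded by the weighted
distance from its modes to a center. We now show that a good center can always be adjoined as a
new mode.

\subsection{Adding Modes}

Fix a nonzero tensor $T$ and a character $\lambda$ on $V$. An \emph{extension} is a character
$\lambda'$ on a finite set $W\supseteq V$ that has $\lambda'(T)=\lambda(T)$ and the same
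distances as $\lambda$ on $V$. An extension of an extension is again an extension.

\begin{lemma}[A mode on a geodesic]\label{lem:ext}
For all $a,b\in V$ and $t\in[0,1]$, there is an extension to $V\cup\{y\}$ with
$\delta'(a,y)=t\,\delta(a,b)$ and $\delta'(y,b)=(1-t)\,\delta(a,b)$.
\end{lemma}

\begin{proof}
For a tensor $U$ on $V\cup\{y\}$, let $U^{y\to a}$ be obtained by merging mode $y$ into mode
$a$. Consider the gauge
\[
 \psi(U)=\lambda(U^{y\to a})^{1-t}\,\lambda(U^{y\to b})^{t}.
\]
It agrees with $\lambda$ on tensors on $V$.

Let $S=T\otimes\bigotimes_{\{i,j\}\subseteq V}E_{ij}(2)$, and suppose that
$S^k\le\bigoplus_iU_i$. Then $S^k=\sum_iU_i'$, where $U_i'\le U_i$ and each $U_i'$ is a tensor
on $V$. Therefore
\[
 \lambda(S)^k\le\sum_i\lambda(U_i')=\sum_i\psi(U_i')\le\sum_i\psi(U_i).
\]
By Lemma~\ref{lem:dual}, some character $\lambda'\le\psi$ has $\lambda'(S)\ge\lambda(S)$. As
$\lambda'\le\lambda$ on each factor of $S$, equality holds on each factor. So $\lambda'$ is an
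extension.

Applying $\lambda'\le\psi$ to the edges $ay$ and $yb$ gives $\delta'(a,y)\le t\,\delta(a,b)$ and
$\delta'(y,b)\le(1-t)\delta(a,b)$. The triangle inequality forces equality in both.
\end{proof}

\begin{lemma}[Steiner bound]\label{lem:steiner}
Suppose that mode $i$ of $T$ has dimension at most $2^{w_i}$. Then every positive probability
vector $\mu$ on $V$ satisfies
\[
 \bigl(\log\lambda(T)\bigr)^2\le
 \Bigl(\sum_i\frac{w_i^2}{\mu_i}\Bigr)\Bigl(\sum_{\{i,j\}}\mu_i\mu_j\,\delta_{ij}^2\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be the second factor on the right. For an extension $\lambda'$ and one of its modes
$y$, put $v'=\sum_{i\in V}\mu_i\,\delta'(i,y)^2$. Let $v$ be the infimum of $v'$ over all such
pairs. By~\eqref{eq:star} and the Cauchy--Schwarz inequality,
\[
 \log\lambda(T)\le\sum_iw_i\,\delta'(i,y)\le\Bigl(v'\sum_iw_i^2/\mu_i\Bigr)^{1/2}.
\]
So it suffices to show $v\le\Sigma$.

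Fix $(\lambda',y)$, a mode $j\in V$ and $t\in(0,1)$. Use Lemma~\ref{lem:ext} to add a mode at
fraction $t$ of the way from $y$ to $j$. Apply~\eqref{eq:cat} with $z=i$ and average with
weights $\mu_i$. This gives
\[
 v\le(1-t)\,v'+t\sum_i\mu_i\delta_{ij}^2-t(1-t)\,\delta'(y,j)^2 .
\]
Averaging over $j$ with weights $\mu_j$ yields $v\le(1-t)^2v'+2t\Sigma$. Letting $v'\to v$, we
obtain $(2-t)v\le2\Sigma$. Now let $t\to0$.
\end{proof}

\subsection{Upper Bounds via Hypercubes}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $d=2^M$ and $V=\{0,1\}^M$, with coordinates indexed modulo $M$. Let $\tau_j$ be the complete
binary tree that splits $V$ by the coordinates $j,j+1,j+2,\dots$ in turn, with its root of
degree two suppressed. By Theorem~\ref{thm:main} and Lemma~\ref{lem:tree}, it suffices to bound
$\lambda(T)$ for the characters $\lambda\le\prod_jF_{\tau_j}^{1/M}$.

We first bound the lengths of the cube edges in a direction $i$. Give these edges nonnegative
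integer weights $u_e$, and let $U=\bigotimes_eE_e(2^{u_e})$. Put $\ell=(i-j)\bmod M$. A node of
$\tau_j$ at depth less than $\ell$ separates none of these edges. At any other node, all
separated edges lie in one subcube of depth $\ell$, which contains $2^{M-1-\ell}$ edges of
direction $i$. The rank of $U_v$ is at most the product of the dimensions of the separated
edges. Hence, by Cauchy--Schwarz, $\log F_{\tau_j}(U)\le\|u\|_2\,2^{(M-1-\ell)/2}$. Averaging over
$j$ and using $\sum_{\ell\ge0}2^{-\ell/2}=2+\sqrt2$, we find
\[
 \sum_eu_e\delta_e\le\frac{2+\sqrt2}{M}\,\|u\|_2\,2^{(M-1)/2}.
\]
By homogeneity and continuity, this holds for all real $u\ge0$, and we take $u_e=\delta_e$.
Write $D(a)=\EE_x\,\delta(x,x+a)^2$, with $x$ uniform and addition modulo two. We have shown
that $D(e_i)\le(2+\sqrt2)^2/M^2$.

Next we use Enflo's argument~\cite{Enf}. Averaging~\eqref{eq:quad} over the quadrilaterals
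$x,\,x+a,\,x+a+b,\,x+b$ gives $D(a+b)\le D(a)+D(b)$. A uniform $a$ has $M/2$ nonzero coordinates
on average, so $\EE_aD(a)\le(2+\sqrt2)^2/(2M)$. For $T\in(\bbF^n)^{\otimes d}$,
Lemma~\ref{lem:steiner} with uniform $\mu$ now gives
\[
 \log\lambda(T)\le d\log n\cdot\sqrt{\tfrac12\,\EE_aD(a)}
 \le\frac{2+\sqrt2}{2}\cdot\frac{d}{\sqrt M}\,\log n .
\]
Here $(2+\sqrt2)/2<1.71$. For general $d$, add one-dimensional modes up to the next power of
two.
\end{proof}

\section{Upper Bounds in Order Four}

For $V=\{1,2,3,4\}$, we obtain better exponents by using the two halves of the proof of
Theorem~\ref{thm:main} separately. We apply Lemma~\ref{lem:dual} to flattening ranks, and only
then bound the cost of contraction and apply Lemma~\ref{lem:sum}. The advantage is that the
summands keep the dimensions of the original tensor. We abbreviate $\RR_{\{1,2\}}$ and
$\RR_{\{1,4\}}$ to $\RR_{12}$ and $\RR_{14}$.

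\subsection{Two Crossing Cuts}

\begin{lemma}[Decomposition with thin cuts]\label{lem:thin}
Let $T$ be a nonzero $4$-mode tensor with dimensions at most $2^w$, and let $\varepsilon>0$. For
some $k\ge1$, the tensor $T^k$ is a sum of at most $2^{\varepsilon k}$ nonzero tensors $T_p$ in
the same variables, each satisfying
\[
 \sqrt{\RR_{12}(T_p)\,\RR_{14}(T_p)}\le2^{\sqrt2\,(w+\varepsilon)k}.
\]
\end{lemma}

\begin{proof}
Let $\psi=\sqrt{\RR_{12}\RR_{14}}$, which is a gauge, and let $\lambda\le\psi$ be a character.
Each of the edges $12,23,34,41$ crosses exactly one of the two cuts, so its length is at most
$1/2$. By~\eqref{eq:quad}, we get $\sum_{\{i,j\}}\delta_{ij}^2\le2$. Lemma~\ref{lem:steiner}
with uniform $\mu$ then gives $\log\lambda(T)\le\sqrt2\,w$.

Put $c=2^{\sqrt2(w+\varepsilon)}$. By Lemma~\ref{lem:dual}, there is a $k_0$ with
$T^{k_0}=U_1+\dots+U_s$ and $\sum_i\psi(U_i)\le c^{k_0}$. Expand the $m$-th power of this sum.
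For each vector $p=(m_1,\dots,m_s)$, let $T_p$ be the sum of the $N_p$ terms in which each $U_i$
occurs $m_i$ times. Flattening ranks are subadditive and multiplicative. By the multinomial
theorem,
\[
 \psi(T_p)\le N_p\prod_i\psi(U_i)^{m_i}\le c^{k_0m}.
\]
There are at most $(m+1)^s$ vectors $p$. Take $k=k_0m$ with $m$ large, and discard the zero
summands.
\end{proof}

\subsection{The Cost of a Node}

Once one cut is thin, contraction leaves us with $3$-mode tensors of a known shape. For
$0<a\le1/\sqrt2$, define
\[
 b(a)=\sqrt{1-\sqrt2\,a+a^2}\ \ge\ 1/\sqrt2 .
\]

\begin{lemma}[Three modes of shape $(1,1,\sqrt2)$]\label{lem:node}
Let $U$ be a nonzero $3$-mode tensor with dimensions at most $2^w$, $2^w$ and $2^{\sqrt2w}$,
where $w>0$. Then every spectral point $\phi$ satisfies
\[
 \log\phi(U)\le w\,\bigl(a\,\delta_{12}+b(a)\,(\delta_{13}+\delta_{23})\bigr).
\]
\end{lemma}

\begin{proof}
Choose points $p_1,p_2,p_3$ in the Euclidean plane with $|p_i-p_j|=\delta_{ij}$, and put
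$(\kappa_1,\kappa_2,\kappa_3)=(1,1,\sqrt2)$. For a point $q$ different from all $p_i$, apply
Lemma~\ref{lem:steiner} with $\mu_i$ proportional to $\kappa_i/|p_i-q|$. The Euclidean
inequality $\sum_{\{i,j\}}\mu_i\mu_j|p_i-p_j|^2\le\sum_i\mu_i|p_i-q|^2$ then gives
\[
 \log\phi(U)\le w\sum_i\kappa_i\,|p_i-q| .
\]
By continuity, this holds for every $q$.

Let $q$ minimize the sum, which is a convex function of $q$. The optimality condition provides
vectors $f_i$ with $|f_i|\le\kappa_i$, $\sum_if_i=0$ and
$\langle f_i,p_i-q\rangle=\kappa_i|p_i-q|$. The minimum is therefore
$\sum_i\langle f_i,p_i\rangle$. Write $f_1=g+h$, $f_2=g-h$ and $f_3=-2g$, so that
$|g|^2\le1/2$ and $|g\pm h|\le1$. For every $t\in[0,1]$,
\[
 \sum_i\langle f_i,p_i\rangle=\langle th,\,p_1-p_2\rangle
 +\langle g+(1-t)h,\,p_1-p_3\rangle+\langle g-(1-t)h,\,p_2-p_3\rangle .
\]
It remains to find $t$ with $|th|\le a$ and $|g\pm(1-t)h|\le b(a)$. If $|h|\le a$, take $t=1$.
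Otherwise take $t=a/|h|$. Then
\begin{align*}
 |g\pm(1-t)h|^2&=t\,|g|^2+(1-t)\,|g\pm h|^2-t(1-t)\,|h|^2\\
 &\le1-\frac{a}{2|h|}-a|h|+a^2\ \le\ 1-\sqrt2\,a+a^2 ,
\end{align*}
by the inequality of arithmetic and geometric means.
\end{proof}

The contraction trees for the cuts $12|34$ and $14|23$ have four internal nodes in total:
\[
 (1\,|\,2\,|\,34),\qquad(3\,|\,4\,|\,12),\qquad(1\,|\,4\,|\,23),\qquad(2\,|\,3\,|\,14).
\]
At each of them, we number the three modes so that the merged pair comes third. The next
statement allows for an additional factor $Z$ whose cost at these nodes is known.

\begin{proposition}[Multiplying by an arbitrary $4$-mode tensor]\label{prop}
Let $Z$ be a nonzero $4$-mode tensor, and let $\alpha,\beta,\gamma\ge0$. Suppose that at each of
the four nodes $v$, all $3$-mode spectral points satisfy
\[
 \log\phi(Z_v)\le\gamma+\alpha\,\delta_{12}+\beta\,(\delta_{13}+\delta_{23}).
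\]
Then for every nonzero $4$-mode tensor $T$ with dimensions at most $2^w$, where $w>0$, and for
every $0<a\le1/\sqrt2$,
\[
 \log\AC(Z\otimes T)\le\gamma+\Phi\bigl(\alpha+aw,\ \beta+b(a)w\bigr).
\]
\end{proposition}

\begin{proof}
Let $\varepsilon>0$ and $w'=w+\varepsilon$, and put
$\xi=\gamma+\Phi(\alpha+aw',\beta+b(a)w')$. Take $k$ and the tensors $T_p$ from
Lemma~\ref{lem:thin}. Then $(Z\otimes T)^k\le\bigoplus_pZ^k\otimes T_p$.

A product of $L\ge1$ of these summands has the form $Z^{kL}\otimes B$. Here $B$ has dimensions
at most $2^{w'kL}$, and at least one of $\RR_{12}(B)$ and $\RR_{14}(B)$ is at most
$2^{\sqrt2w'kL}$. Choose the tree of that cut. At both of its nodes, $B_v$ is equivalent to a
tensor as in Lemma~\ref{lem:node}, with parameter $w'kL$. That lemma, the hypothesis on $Z$
and~\eqref{eq:rect} give $\log\phi(Z_v^{kL}\otimes B_v)\le kL\xi$ for all spectral points
$\phi$. By Strassen's duality and Lemma~\ref{lem:tree}, we conclude that
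$\AC(Z^{kL}\otimes B)\le2^{kL\xi}$.

Lemma~\ref{lem:sum} with $c_p=2^{k\xi}$ now yields $\log\AC(Z\otimes T)\le\varepsilon+\xi$. Let
$\varepsilon\to0$.
\end{proof}

\subsection{Deriving Concrete Bounds}

We use the values $b(0.5)<0.7369$ and $b(0.41)<0.767$.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
(a) Take $Z=\unit1$, $\alpha=\beta=\gamma=0$, $w=\log n$ and $a=0.5$. Since $\Phi$ is
homogeneous, Proposition~\ref{prop} gives
\[
 \eta_4\le\Phi(0.5,\,0.7369)<1.5085 .
\]

(b) Write $T_{K_4,2}=T_{C_4,2}\otimes X$, where $C_4$ is the cycle $1234$ and
$X=E_{13}(2)\otimes E_{24}(2)$. All modes of $X$ have dimension two. At each of the four nodes,
$T_{C_4,2}$ becomes a triangle. We may thus take $Z=T_{C_4,2}$, $\gamma=0$ and
$\alpha=\beta=w=1$. With $a=0.41$, we obtain
\[
 \log\AC(T_{K_4,2})\le\Phi(1.41,\,1.767)<3.7307 .
\]
Since $T_{K_4,2}^k=T_{K_4,2^k}$, the claim follows by rounding $n$ up to a power of two.

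(c) Let $H=H_2$, so that $H^k=H_{2^k}$. We have $H=G_1\otimes G_2\otimes G_3\otimes G_4$, where
$G_i$ is the diagonal tensor of size two on the three modes other than $i$.
Strassen~\cite{Str87} showed that the $k$-th power of $2\times2$ matrix multiplication, which is
$T_{K_3,2}^k$, restricts to a diagonal tensor of size $4^{k-o(k)}$. Apply this to the four
triangles of $K_4$, which cover every edge twice. We get $H^{2k-o(k)}\le T_{K_4,4}^k$, and hence
\[
 \AC(H)^3\le\AC(H\otimes T_{K_4,4})=\AC(Z\otimes X^2),\qquad\text{where }Z=H\otimes T_{C_4,4}.
\]
At each of the four nodes, two of the $G_i$ remain diagonal tensors on three modes. The other
two become the edges from the single modes to the merged pair. Therefore
\[
 \log\phi(Z_v)=2+2\,\delta_{12}+3\,(\delta_{13}+\delta_{23}).
\]
Proposition~\ref{prop} with $w=2$ and $a=0.5$ gives
\[
 3\log\AC(H)\le2+\Phi(3,\,4.4738)<11.1418<3\cdot3.714 .\qedhere
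\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
Work over $\mathbb Q$, and fix an exponent strictly between $\log\AC(H)$ and $3.714$. The proof
of Theorem~\ref{thm:four}(c) attains this exponent using finitely many fixed restrictions and
rank decompositions. Zorn's lemma serves only to show that they exist. The circuit for $H_{2^k}$
is assembled from them by Yates's algorithm, sums over words and substitutions of constants. It
can therefore be written down in time within a factor $k^{O(1)}$ of its size. Its constants are
defined modulo all but finitely many primes. Hence we can evaluate $H_n$ on integers of
$(\log n)^{O(1)}$ bits by Chinese remaindering, with polylogarithmic overhead.

Substituting the indicator of the hyperedges into all four modes gives $24$ times the number of
$4$-hypercliques.

For Max-$3$-SAT we use the standard reduction; see~\cite{LVW}. Divide the variables into four
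groups of size at most $\lceil n/4\rceil$. Assign each clause to a group that it avoids. Mode
$i$ is indexed by the assignments to the groups other than $i$. Let its entry be $x^s$, where
$s$ is the number of satisfied clauses among those assigned to group $i$. The tetrahedron tensor
then evaluates to a polynomial in $x$ whose degree is the optimum. We recover it by evaluating at
$n^{O(1)}$ integers and interpolating. The running time is $O(1.904^n)$, because
$2^{3.714/4}<1.904$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALPPW} J.~Alman, B.~Li, N.~Pant, K.~Pratt, and R.~Williams. Finding hypercliques faster
than brute force. arXiv:2611.05082, 2026.
\bibitem{ABZ} A.~Amanov, M.~van den Berg, and J.~Zuiddam. Multiplying matrices via polynomials:
exposition and barriers. arXiv:2610.30054, 2026.
\bibitem{AKK} P.~Austrin, P.~Kaski, and K.~Kubjas. Tensor network complexity of multilinear
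maps. \emph{Theory of Computing} 18(16):1--54, 2022.
\bibitem{Ber} V.~G. Berkovich. \emph{Spectral Theory and Analytic Geometry over Non-Archimedean
Fields}. American Mathematical Society, 1990.
\bibitem{BCK} C.~Brand, R.~Curticapean, P.~Kaski, B.~Li, I.~Orzel, T.~Seppelt, and J.~Wang.
Beyond bilinear complexity: What works and what breaks with many modes? arXiv:2602.11975, 2026.
\bibitem{CIMY} T.~M. Chan, R.~Itakura, Z.~Ma, and Y.~Yu. The 3-uniform hyperclique hypothesis is
false. arXiv:2611.06813, 2026.
\bibitem{Ant} Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Manuscript, October
2026.
\bibitem{Enf} P.~Enflo. On the nonexistence of uniform homeomorphisms between $L_p$-spaces.
\emph{Ark. Mat.} 8:103--105, 1969.
\bibitem{Fis} N.~Fischer. The hyperclique hypothesis is false. arXiv:2611.03880, 2026.
\bibitem{LVW} A.~Lincoln, V.~Vassilevska Williams, and R.~Williams. Tight hardness for shortest
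cycles and paths in sparse graphs. In \emph{Proc. SODA}, 2018.
\bibitem{OAIub} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint,
github.com/openai/math, October 2026.
\bibitem{OAIeth} OpenAI. The Exponential Time Hypothesis is false. Preprint,
github.com/openai/math, October 2026.
\bibitem{OAIgeo} OpenAI. Preprint on the $\mathrm{CAT}(0)$ geometry of the asymptotic spectrum,
2026. Section~2.2, Corollary~3.4 and Theorem~4.3, as quoted in~\cite[Section~2.3]{WCLG}.
\bibitem{Str87} V.~Strassen. Relative bilinear complexity and matrix multiplication.
\emph{J. Reine Angew. Math.} 375/376:406--443, 1987.
\bibitem{Str88} V.~Strassen. The asymptotic spectrum of tensors. \emph{J. Reine Angew. Math.}
384:102--152, 1988.
\bibitem{Stu} K.-T. Sturm. Probability measures on metric spaces of nonpositive curvature.
\emph{Contemp. Math.} 338:357--390, 2003.
\bibitem{Uzn} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products.
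arXiv:2610.10494, 2026.
\bibitem{VZ} P.~Vrana and J.~Zuiddam. The asymptotic spectrum of tensors is connected.
arXiv:2611.34664, 2026.
\bibitem{WCLG} Z.~Wang, Y.~Cao, H.~Li, and X.-S. Gao. Three-block bounds for the asymptotic rank
of weighted graph tensors. arXiv:2611.37796, 2026.
\bibitem{Zhou} H.~Zhou. Asymptotic rank of weighted graph tensors via completely positive bounds.
arXiv:2610.34273, 2026.
\end{thebibliography}

\end{document}
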